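\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divv}{div}
\newcommand{\ix}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Hilbert numbers grow faster than every polynomial]
{The Hilbert numbers grow faster than every polynomial:\\
a negative answer to Smale's thirteenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H(n)$ be the supremum of the number of limit cycles of a real planar
polynomial vector field of degree at most $n$. Smale's thirteenth problem
asks whether $H(n)\le n^{C}$ for a universal constant $C$. We show that the
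answer is no: for all large $n$,
\[
H(n)\ \ge\ n^{\frac16\sqrt{\log n/\log\log n}} .
\]
The best previous lower bound had order $n^4$. Our limit cycles are
hyperbolic and nested, and they surround the only equilibrium of the field.
The proof is elementary and self-contained.
\end{abstract}

\maketitle

\section{Introduction}

The second part of Hilbert's sixteenth problem asks how many limit cycles a
system
\[
\dot x=P(x,y),\qquad \dot y=Q(x,y)
\]
can have when $P,Q$ are real polynomials of degree at most $n$. Let
$H(n)\in\mathbb N\cup\{\infty\}$ be the supremum of this number. In
Problem~13 of his list \cite{Sm}, Smale gave the question a quantitative form:
\begin{quote}
Is there a universal constant $C$ such that $H(n)\le n^C$?
\end{quote}

\subsection*{Previous results}
Explicit upper bounds are known for special classes of systems, for example
through the Dulac functions used by Gasull and Giacomini \cite{GG}. A proof
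that $H(n)$ is finite for every $n$ was announced by OpenAI in 2026 (see the
discussion in \cite{LQS}). We do not use it.

All previous lower bounds are polynomial in $n$. Otrokov \cite{Ot} obtained
the order $n^2$. Christopher and Lloyd \cite{CL} obtained $n^2\log n$, with
later refinements in \cite{IS,HL}. In 2026, Qin and Sun \cite{QS} reached
$n^2\log^2n$, and Liu, Qin and Sun \cite{LQS} reached $n^{2.221004}$. The best
bound known to us is that of the preprint \cite{Q4}, which constructs fields
of degree at most $12m$ with $m^4$ nested hyperbolic limit cycles. It gives
$\liminf H(n)/n^4\ge 12^{-4}$.

\subsection*{New results}
Say that a vector field has a \emph{nest of size $Z$} if its only equilibrium
in $\R^2$ is a hyperbolic focus at the origin, and the origin is surrounded by
$Z$ nested hyperbolic limit cycles that are alternately attracting and
repelling. The field may have further limit cycles.

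\begin{theorem}\label{thm:main}
For every integer $q\ge4$ there is a real planar polynomial vector field of
degree at most $q^{4q^2}$ with a nest of size at least
$\frac12\bigl(q^{q(q-1)(q-2)}-1\bigr)$. Consequently, for all sufficiently
large $n$,
\[
H(n)\ \ge\ \exp\left(\frac{(\log n)^{3/2}}{6\,(\log\log n)^{1/2}}\right).
\]
In particular $H(n)/n^C\to\infty$ for every $C$, and Smale's question has a
negative answer.
\end{theorem}

This follows from a statement with three free parameters.

\begin{theorem}\label{thm:general}
Let $r,h,b\ge2$ be integers and put $D=b(r+1)^h$. There is a real planar
polynomial vector field of degree at most $29\,D^r(2r^2h^2b)^h$ with a nest of
size at least $\frac12\bigl(b^{rh}D^{-r}-1\bigr)$.
\end{theorem}

For fixed $r,h$ and $b\to\infty$, the degree is $O(b^{r+h})$, while the number
of limit cycles is at least a constant times $b^{r(h-1)}$. The ratio
$r(h-1)/(r+h)$ is unbounded, which already answers Smale's question.

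Hyperbolic limit cycles persist under perturbation. The lower bounds on their
number therefore hold on nonempty open sets of polynomial fields, and hence
for some fields with integer coefficients. We also show that the polynomials
used in the Bendixson--Dulac method of \cite{GG} cannot have polynomially
bounded degree (Corollary~\ref{cor:dulac}). Our fields are not Li\'enard
systems, and we make no claim about that special case, which Smale also
discusses.

\subsection*{Outline, and sources of the ideas}
The proof has three parts.

In Section~\ref{sec:words} we consider compositions of a few simple flows on
the line. We show that any function built from exponentials $e^{\lambda s}$ by
a short formula of small depth is a limit of rescaled displacement functions
of short compositions. Sums come from composition and products from
commutators. Simulating formulas by commutators is an idea from complexity
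theory, due to Barrington \cite{Ba} and to Ben-Or and Cleve \cite{BC}.

In Section~\ref{sec:plane} we approximate any composition of $J$ such flows by
the half-turn map of a polynomial field of degree at most $4J+1$. The strategy
of building a composition of one-dimensional maps and then realizing it in the
plane is also used in \cite{LQS}, with different maps and a different
realization.

Section~\ref{sec:sum} contains the main construction: a short formula in
exponentials with superpolynomially many sign changes. Its use of many scales
and of repeated copies is inspired by the lower bounds for parametric shortest
paths of Carstensen \cite{Ca} and of Mulmuley and Shah \cite{MS}; see also
\cite{GR}. For the links between such problems, Newton polygons and algebraic
complexity, see \cite{KPTT,HY}. The shortest path constructions reuse
intermediate results, which a formula cannot do. We replace this reuse by the
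extraction of one coefficient of a polynomial in $r$ auxiliary variables,
carried out by interpolation (a trick usually credited to Ben-Or). The key
point is that the same $r$ variables serve all $h$ layers of the construction.

\section{Computing with flows on the line}\label{sec:words}

We give $C^\infty(\R)$ the topology of uniform convergence of each derivative
on compact sets, and we fix a metric $\dist$ that defines it. All limits of
functions in this section are taken in this topology. Let
$G\subset C^\infty(\R)$ be the group of increasing diffeomorphisms of $\R$. We
use the standard facts that composition is jointly continuous on
$C^\infty(\R)$ and that inversion is continuous on $G$.

An \emph{elementary field} is a function
\begin{equation}\label{eq:elem}
V(s)=\frac{\alpha+\beta e^s}{1+\gamma e^s},
\qquad \alpha,\beta\in\R,\quad \gamma>0 .
\end{equation}
Both $V$ and $V'$ are bounded on $\R$, so $\dot s=V(s)$ has a complete flow.
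An \emph{elementary map} is the time-one map of such a flow. Constants are
elementary fields, and so are real multiples of elementary fields. Hence all
translations are elementary maps, and so is the time-$t$ map of any elementary
field, for every $t\in\R$.

A \emph{word of length $J$} is a composition of $J$ elementary maps. For
$J\ge1$ let $W_J$ be the closure in $G$ of the set of words of length $J$.
Then
\[
W_J\subset W_{J+1},\qquad W_J^{-1}=W_J,\qquad W_J\circ W_K\subset W_{J+K}.
\]
Let $T_J$ be the set of $u\in C^\infty(\R)$ for which there are maps
$g_\delta\in W_J$, $\delta>0$, with
\[
\frac{g_\delta-\id}{\delta}\longrightarrow u\qquad(\delta\downarrow0).
\]
No regularity of $g_\delta$ in $\delta$ is required. Clearly
$T_J\subset T_{J+1}$.

\begin{lemma}\label{lem:tangent}
\leavevmode
\begin{enumerate}
\item[(a)] $T_J$ is closed in $C^\infty(\R)$ and is stable under
multiplication by real constants.
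\item[(b)] If $u\in T_J$ and $v\in T_K$, then $u+v\in T_{J+K}$ and
$u'v-uv'\in T_{2J+2K}$.
\item[(c)] $e^{\lambda s}\in T_7$ for every $\lambda\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\psi_\delta(u)=\inf_{g\in W_J}\dist\bigl((g-\id)/\delta,\,u\bigr)$.
Then $u\in T_J$ if and only if $\psi_\delta(u)\to0$ as $\delta\downarrow0$.
Each $\psi_\delta$ is $1$-Lipschitz, so $T_J$ is closed. Positive multiples
are obtained by rescaling $\delta$, and $0\in T_J$ because $\id\in W_J$. If
$g_\delta=\id+\delta u_\delta\in W_J$ with $u_\delta\to u$, then
$g_\delta^{-1}=\id-\delta\,u_\delta\circ g_\delta^{-1}$ and
$g_\delta^{-1}\to\id$. Hence $-u\in T_J$.

(b) Take $f_\delta=\id+\delta u_\delta\in W_J$ and
$g_\delta=\id+\delta v_\delta\in W_K$ with $u_\delta\to u$ and
$v_\delta\to v$. The identity
\[
f_\delta\circ g_\delta=\id+\delta\,(v_\delta+u_\delta\circ g_\delta)
\]
proves the first claim. Subtracting the same identity for
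$g_\delta\circ f_\delta$ gives
$f_\delta\circ g_\delta-g_\delta\circ f_\delta=\delta^2w_\delta$, where
\[
w_\delta(s)=v_\delta(s)\int_0^1u_\delta'\bigl(s+\tau\delta v_\delta(s)\bigr)\,d\tau
-u_\delta(s)\int_0^1v_\delta'\bigl(s+\tau\delta u_\delta(s)\bigr)\,d\tau .
\]
Thus $w_\delta\to u'v-uv'$. The commutator
\[
(f_\delta\circ g_\delta)\circ(g_\delta\circ f_\delta)^{-1}
=\id+\delta^2\,w_\delta\circ(g_\delta\circ f_\delta)^{-1}
\]
lies in $W_{2J+2K}$, and $(g_\delta\circ f_\delta)^{-1}\to\id$. Taking
$\delta^2$ as the new parameter proves the second claim.

(c) Every elementary field lies in $T_1$, as its time-$\delta$ maps show. In
particular $1\in T_1$. By (a), $T_1$ also contains
\[
e^s=\lim_{\gamma\downarrow0}\frac{e^s}{1+\gamma e^s}
\qquad\text{and}\qquad
e^{-s}=\lim_{\gamma\to\infty}\frac{\gamma}{1+\gamma e^s}.
\]

We claim that for $\lambda>0$ the dilation $A_\lambda(s)=\lambda s$ lies in
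$W_3$. The field $V=(1+e^s)/(\lambda+e^s)$ is elementary. The function
\[
\Phi(s)=\lambda s+(1-\lambda)\log(1+e^s)
\]
belongs to $G$ and satisfies $\Phi'=1/V$. So the flow $\varphi^t$ of $V$
satisfies $\Phi\circ\varphi^t=\Phi+t$. For $R>0$ consider the word of
length~$3$
\[
f_R(s)=\varphi^{(\lambda+1)R}(s-R)-R .
\]
It satisfies $\Phi_R^+\circ f_R=\Phi_R^-$, where
\begin{align*}
\Phi_R^+(s)&=\Phi(s+R)-R=s+(1-\lambda)\log(1+e^{-s-R}),\\
\Phi_R^-(s)&=\Phi(s-R)+\lambda R=\lambda s+(1-\lambda)\log(1+e^{s-R}).
\end{align*}
As $R\to\infty$ we have $\Phi_R^+\to\id$ and $\Phi_R^-\to A_\lambda$ in $G$.
Hence $f_R\to A_\lambda$, which proves the claim.

Finally, take $g_\delta\in W_1$ with $(g_\delta-\id)/\delta\to e^{\pm s}$.
Then $A_\lambda^{-1}\circ g_\delta\circ A_\lambda\in W_7$ and
\[
\frac{A_\lambda^{-1}\circ g_\delta\circ A_\lambda-\id}{\delta}
\longrightarrow\frac{e^{\pm\lambda s}}{\lambda}.
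\]
Together with (a), this proves (c).
\end{proof}

For $u\in C^\infty(\R)$ define
\[
\cost(u)=\min\{J\ge1:\ e^{\lambda s}u\in T_J\text{ for all }\lambda\in\R\},
\]
with $\min\emptyset=\infty$. Asking for all $\lambda$ at once lets us turn
brackets into products.

\begin{lemma}\label{lem:cost}
\leavevmode
\begin{enumerate}
\item[(a)] $\cost(1)\le7$, and $\cost(\alpha e^{\lambda s}u)\le\cost(u)$ for
all $\alpha,\lambda\in\R$.
\item[(b)] $\cost(u+v)\le\cost(u)+\cost(v)$.
\item[(c)] $\cost(uv)\le2\cost(u)+2\cost(v)$.
\item[(d)] A product of $N\ge1$ functions, each of cost at most $C$, has cost
at most $2N^2C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow at once from Lemma~\ref{lem:tangent}.

For (c), assume that $J=\cost(u)$ and $K=\cost(v)$ are finite, and fix
$\lambda$. For every $\Lambda>0$ we have
$\tilde u=e^{(\lambda+\Lambda)s}u\in T_J$ and
$\tilde v=e^{-\Lambda s}v\in T_K$. By Lemma~\ref{lem:tangent}, the set
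$T_{2J+2K}$ contains
\[
\frac{\tilde u'\tilde v-\tilde u\tilde v'}{2\Lambda}
=e^{\lambda s}uv+\frac{e^{\lambda s}(\lambda uv+u'v-uv')}{2\Lambda}.
\]
This set is closed, so letting $\Lambda\to\infty$ gives
$e^{\lambda s}uv\in T_{2J+2K}$.

For (d), multiply the factors along a binary tree of depth
$\lceil\log_2N\rceil$. By (c), each of the $N$ factors contributes at most
$2^{\lceil\log_2N\rceil}C\le2NC$ to the cost.
\end{proof}

These bounds do not depend on the sizes of the coefficients or of the
exponents.

\section{From words to limit cycles}\label{sec:plane}

We say that a function $u$ has \emph{$Z$ sign changes} if there are points
$s_0<\dots<s_Z$ at which its values are nonzero and alternate in sign.

\begin{proposition}\label{prop:plane}
If $\cost(u)\le J$ and $u$ has $Z$ sign changes, then there is a real planar
polynomial vector field of degree at most $4J+1$ with a nest of size $Z$.
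\end{proposition}

\begin{proof}
\emph{Step 1: a word.}
Let $s_0<\dots<s_Z$ be as above. Since $u\in T_J$, there is $g\in W_J$ with
\begin{equation}\label{eq:signs}
\bigl(g(s_i)-s_i\bigr)\,u(s_i)>0\qquad(0\le i\le Z).
\end{equation}
This condition is open, so we may take $g$ to be an actual word
$\varphi_J\circ\dots\circ\varphi_1$. Here $\varphi_j$ is the time-one map of
an elementary field $V_j$, whose parameters in \eqref{eq:elem} we denote by
$\alpha_j,\beta_j,\gamma_j$.

\emph{Step 2: an equation on the cylinder.}
Let $I_j=[(j-1)\pi/J,\,j\pi/J]$, and let $\theta_j$ be its midpoint. For
$\varepsilon>0$ put
\[
K_j(\theta)=\frac1\pi\,
\frac{\varepsilon}{\sin^2(\theta-\theta_j)+\varepsilon^2\cos^2(\theta-\theta_j)} .
\]
This function is positive and $\pi$-periodic, and $\int_0^\pi K_j=1$. As
$\varepsilon\to0$, it tends to $0$ uniformly on $[0,\pi]\setminus I_j$, so
$\int_{I_j}K_j\to1$. For $\mu\in\R$ consider the equation
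\begin{equation}\label{eq:cyl}
\frac{ds}{d\theta}=\mu+\sum_{j=1}^JK_j(\theta)V_j(s).
\end{equation}
Its right side is smooth and bounded, so all solutions are global. Let
$\Pi_{\varepsilon,\mu}\in G$ be the map $s(0)\mapsto s(\pi)$.

Take $\mu=0$. On $I_j$, compare a solution of \eqref{eq:cyl} with the solution
of $ds/d\theta=K_j(\theta)V_j(s)$ that has the same value at the left
endpoint. By Gronwall's inequality they differ on $I_j$ by at most
\[
e^{\|V_j'\|_\infty}\sum_{i\ne j}\|V_i\|_\infty\int_{I_j}K_i ,
\]
which tends to $0$ with $\varepsilon$. The transition map of the second
equation across $I_j$ is the flow of $V_j$ for time $\int_{I_j}K_j$. Therefore
the transition map of \eqref{eq:cyl} across $I_j$ tends uniformly to
$\varphi_j$, and $\Pi_{\varepsilon,0}\to g$ pointwise. Fix $\varepsilon$ so
small that \eqref{eq:signs} holds with $\Pi_{\varepsilon,0}$ in place of $g$.
It then holds for $\Pi_{\varepsilon,\mu}$ for all small $|\mu|$.

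\emph{Step 3: simple fixed points.}
The variational equation gives $\partial_\mu\Pi_{\varepsilon,\mu}(s)>0$. Hence
\[
\Gamma=\{(s,\mu):\Pi_{\varepsilon,\mu}(s)=s\}
\]
is a smooth one-dimensional manifold. The critical points of the function
$\mu$ on $\Gamma$ are exactly the points where
$\partial_s\Pi_{\varepsilon,\mu}=1$. By Sard's theorem we can fix a regular
value $\mu$ as close to $0$ as we wish. Write $\Pi=\Pi_{\varepsilon,\mu}$.
Then $\Pi-\id$ has only simple zeros, and by \eqref{eq:signs} at least $Z$ of
them lie in $[s_0,s_Z]$. Choose $Z$ consecutive zeros. The sign of $\Pi'-1$
alternates along them.

\emph{Step 4: the polynomial field.}
Put $\varrho=x^2+y^2$ and
\[
Q_j=(y\cos\theta_j-x\sin\theta_j)^2
+\varepsilon^2(x\cos\theta_j+y\sin\theta_j)^2 .
\]
Define two polynomials of degree at most $4J$:
\[
A=\prod_{j=1}^JQ_j\,(1+\gamma_j\varrho),\qquad
B=\mu A+\frac\varepsilon\pi\sum_{j=1}^J\varrho\,(\alpha_j+\beta_j\varrho)
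\prod_{i\ne j}Q_i\,(1+\gamma_i\varrho).
\]
Both vanish at the origin, and $A>0$ elsewhere. The system
\begin{equation}\label{eq:field}
\dot x=-yA+\tfrac12xB,\qquad \dot y=xA+\tfrac12yB
\end{equation}
has degree at most $4J+1$. Let $\theta$ be the polar angle and
$s=\log\varrho$. Then $\dot\theta=A$ and $\dot s=B$. Since
$K_j(\theta)=\varepsilon\varrho/(\pi Q_j)$, the equation $ds/d\theta=B/A$ is
exactly \eqref{eq:cyl}.

Equation \eqref{eq:cyl} is $\pi$-periodic, so the return map of
\eqref{eq:field} to the positive $x$-axis is $\Pi\circ\Pi$ in the coordinate
$s$. A fixed point $s$ of $\Pi$ gives a periodic orbit with multiplier
$\Pi'(s)^2$, and this orbit is a graph over the angle $\theta$. Since
$\Pi'>0$, the $Z$ chosen fixed points give $Z$ nested hyperbolic limit cycles
of alternating stability.

Finally, add $\nu\,(x-y,\,x+y)$ to the field, with $\nu>0$ so small that these
cycles persist. The added term is the linear part of the new field, so the
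origin is a hyperbolic focus. It is the only equilibrium, because now
$\dot\theta=A+\nu>0$.
\end{proof}

\section{An exponential sum of low cost with many sign changes}\label{sec:sum}

\begin{proposition}\label{prop:sum}
Let $r,h,b\ge2$ be integers, $m=rh$ and $D=b(r+1)^h$. There is a finite real
linear combination $u$ of exponentials $e^{\lambda s}$, $\lambda\in\R$, that
has at least $\frac12(b^mD^{-r}-1)$ sign changes and satisfies
\[
\cost(u)\le7D^r(2m^2b)^h .
\]
\end{proposition}

Here is the idea. For small $\eta>0$, encode a string of digits
$a_1,\dots,a_m\in\{0,\dots,b-1\}$ by $x=\sum a_k\eta^k$. For large $L$, each
of the $b^m$ terms of $\sum_a\pm\exp\bigl(L(sx-x^2/2)\bigr)$ dominates all the
others at $s=x$. But $x^2$ couples every pair of digits, so this sum does not
factor. We therefore split the digits into $h$ layers of $r$ digits. Each
digit interacts with its own private copies of the digits in earlier layers,
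and this gives a formula with only $h$ nested sums. The interactions inside a
layer are dropped. Their effect is supplied by the Lagrange multipliers of $r$
linear constraints, which are shared by all layers.

\subsection{The forest and the energy}
Write each $k\in\{1,\dots,m\}$ uniquely as
\[
k=\ix jp:=(j-1)r+p,\qquad 1\le j\le h,\quad 1\le p\le r .
\]
Call $j$ the \emph{layer} and $p$ the \emph{column} of $k$. Write $i\prec k$
if the layer of $i$ is smaller than the layer of $k$. This implies $i<k$.

Define labelled rooted trees $\mathcal T_1,\dots,\mathcal T_m$ recursively.
The root of $\mathcal T_k$ has label $k$, and below it hangs one copy of
$\mathcal T_i$ for each $i\prec k$. Let $\mathcal F$ be the disjoint union of
$\mathcal T_1,\dots,\mathcal T_m$. For a vertex $v$ of $\mathcal F$, let
$k(v)$ be its label and $p(v)$ the column of its label. Write $v\to v'$ if
$v'$ is a child of $v$. Thus every vertex with label $k$ has exactly one child
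with label $i$ for each $i\prec k$, and no other children.

Let $N_j$ be the number of vertices of $\mathcal T_k$ for $k$ in layer $j$.
Then $N_j=1+r(N_1+\dots+N_{j-1})$, so $N_j=(r+1)^{j-1}$. Hence $\mathcal F$
has $(r+1)^h-1$ vertices.

Let $\Omega=\{0,1,\dots,b-1\}$. An \emph{assignment} is a family $a=(a_v)$ of
elements of $\Omega$ indexed by the vertices of $\mathcal F$. Its
\emph{degree} is the vector
\[
\deg a=\Bigl(\sum_{v:\,p(v)=p}a_v\Bigr)_{1\le p\le r}\in\{0,\dots,D-1\}^r .
\]
Each string $d\in\Omega^m$ defines an assignment $a^d$ by $a^d_v=d_{k(v)}$.

Let $0<\eta<1$. For $i=\ix{j'}{p'}\prec k=\ix jp$ define
\begin{equation}\label{eq:w}
w_{k,i}=-\eta^{k+i}+
\begin{cases}
\eta^{\ix{j'}{p}+i}&\text{if }p'<p,\\
0&\text{if }p'\ge p.
\end{cases}
\end{equation}
We have $k>i$, and also $\ix{j'}{p}>i$ when $p'<p$. Therefore
\begin{equation}\label{eq:wsmall}
|w_{k,i}|\le2\eta^{2i+1}.
\end{equation}
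Define the \emph{energy}
\begin{equation}\label{eq:E}
E(a,s)=\sum_v\Bigl(\eta^{k(v)}s\,a_v-\tfrac12\eta^{2k(v)}a_v^2\Bigr)
+\sum_{v\to v'}w_{k(v),k(v')}\,a_va_{v'} .
\end{equation}
It is an affine function of $s$. For $d\in\Omega^m$ put
\[
s_d=\sum_{k=1}^md_k\eta^k .
\]

\begin{lemma}\label{lem:key}
If $\eta$ is small enough in terms of $r,h,b$, then the numbers $s_d$ are
pairwise distinct and the following holds. For every $d\in\Omega^m$ and every
assignment $a\ne a^d$ with $\deg a=\deg a^d$,
\[
E(a,s_d)<E(a^d,s_d).
\]
\end{lemma}

\begin{proof}
The $s_d$ are distinct as soon as $\eta\le1/b$. Below, the constants in
$O(\cdot)$ depend only on $r,h,b$.

Fix $d$. Define the multipliers
\[
\zeta_p=-\sum_{j'=1}^h\ \sum_{p'<p}
\eta^{\ix{j'}{p}+\ix{j'}{p'}}\,d_{\ix{j'}{p'}}
\qquad(1\le p\le r),
\]
and the quadratic polynomial
\[
\widetilde E(a)=E(a,s_d)+\sum_v\zeta_{p(v)}a_v
\]
in the real variables $a_v$. On assignments, the added term depends only on
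$\deg a$. So it suffices to prove that $\widetilde E(a)<\widetilde E(a^d)$ for
\emph{every} assignment $a\ne a^d$.

We first show that, for every vertex $v$,
\begin{equation}\label{eq:grad}
\frac{\partial\widetilde E}{\partial a_v}(a^d)=O\bigl(\eta^{2k(v)+1}\bigr).
\end{equation}
Let $k=k(v)=\ix jp$. The edge from $v$ to its parent, if there is one,
contributes $O(\eta^{2k+1})$ by \eqref{eq:wsmall}. Hence
\begin{equation}\label{eq:grad2}
\frac{\partial\widetilde E}{\partial a_v}(a^d)
=\bigl(\eta^ks_d-\eta^{2k}d_k\bigr)+\zeta_p+\sum_{i\prec k}w_{k,i}d_i
+O(\eta^{2k+1}).
\end{equation}
Put
\[
S=\sum_{i\prec k}\eta^{k+i}d_i,\qquad
S_{j'}=\sum_{p'<p}\eta^{\ix{j'}{p}+\ix{j'}{p'}}\,d_{\ix{j'}{p'}}
\quad(1\le j'\le h).
\]
The indices $i<k$ are the indices $i\prec k$ together with the $\ix j{p'}$
with $p'<p$. Also $S_{j'}=O(\eta^{2k+1})$ for $j'>j$, because every index in
such a layer exceeds $k$. The three main terms of \eqref{eq:grad2} are
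therefore
\begin{align*}
\eta^ks_d-\eta^{2k}d_k&=S+S_j+O(\eta^{2k+1}),\\
\zeta_p&=-\sum_{j'<j}S_{j'}-S_j+O(\eta^{2k+1}),\\
\sum_{i\prec k}w_{k,i}d_i&=-S+\sum_{j'<j}S_{j'},
\end{align*}
where the last line comes from \eqref{eq:w}. Their sum is $O(\eta^{2k+1})$.
This proves \eqref{eq:grad}.

Now let $a\ne a^d$ be an assignment and put $\Delta_v=a_v-a^d_v$. These are
integers with $|\Delta_v|<b$. Since $\widetilde E$ is quadratic,
\[
\widetilde E(a)-\widetilde E(a^d)
=\sum_v\frac{\partial\widetilde E}{\partial a_v}(a^d)\,\Delta_v
+\sum_{v\to v'}w_{k(v),k(v')}\Delta_v\Delta_{v'}
-\frac12\sum_v\eta^{2k(v)}\Delta_v^2 .
\]
Let $k_0$ be the smallest label of a vertex $v$ with $\Delta_v\ne0$. The first
sum is $O(\eta^{2k_0+1})$ by \eqref{eq:grad}. The second is
$O(\eta^{2k_0+1})$ by \eqref{eq:wsmall}. The third is at least $\eta^{2k_0}$.
Hence
\[
\widetilde E(a)-\widetilde E(a^d)\le\eta^{2k_0}\bigl(-\tfrac12+O(\eta)\bigr).
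\]
This is negative for small $\eta$, uniformly in $a$ and $d$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sum}}
Fix $\eta$ as in Lemma~\ref{lem:key}.

\emph{Choice of a degree.}
There are $b^m$ strings $d$ and at most $D^r$ degrees. So there is a vector
$\kappa$ for which the set
\[
\mathcal S=\{d\in\Omega^m:\deg a^d=\kappa\}
\]
has at least $b^mD^{-r}$ elements. Order $\mathcal S$ by increasing $s_d$.

\emph{Choice of signs.}
For each of the $m$ roots $v$ of $\mathcal F$ and each $c\in\Omega$, choose a
sign $\sigma_v(c)\in\{\pm1\}$, independently and uniformly at random. For all
other vertices put $\sigma_v\equiv1$. Set $\sigma(a)=\prod_v\sigma_v(a_v)$.

Suppose $d\ne d'$, say $d_k\ne d'_k$, and let $v$ be the root of $\mathcal F$
with label $k$. The random sign $\sigma_v(d_k)$ occurs exactly once in the
product $\sigma(a^d)\sigma(a^{d'})$. So this product equals $-1$ with
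probability $\frac12$. The expected number of sign changes in the sequence
$(\sigma(a^d))_{d\in\mathcal S}$ is therefore $\frac12(|\mathcal S|-1)$. Fix a
choice of signs with at least this many changes.

\emph{The function $u$.}
For $L>0$ put
\[
u(s)=\sum_{a:\ \deg a=\kappa}\sigma(a)\,e^{L\,E(a,s)} .
\]
By Lemma~\ref{lem:key}, for each $d\in\mathcal S$ we have
\[
e^{-L\,E(a^d,s_d)}\,u(s_d)\longrightarrow\sigma(a^d)\qquad(L\to\infty).
\]
Fix $L$ so large that $\sigma(a^d)\,u(s_d)>0$ for all $d\in\mathcal S$. Then
$u$ has at least $\frac12(b^mD^{-r}-1)$ sign changes.

\emph{The cost of $u$.}
For $z=(z_1,\dots,z_r)$ consider the sum over all assignments
\[
F(z,s)=\sum_a\sigma(a)\,e^{L\,E(a,s)}\prod_vz_{p(v)}^{a_v}.
\]
This is a polynomial in $z$ of degree less than $D$ in each variable, and
$u(s)$ is its coefficient of $z^\kappa$. By Lagrange interpolation in each
variable, there are real numbers $\ell_z$, independent of $s$, such that
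\begin{equation}\label{eq:interp}
u(s)=\sum_{z\in\{1,\dots,D\}^r}\ell_z\,F(z,s).
\end{equation}

Fix $z$. For a vertex $v$ with label $k$ and a real number $\xi$, define
recursively
\begin{equation}\label{eq:rec}
F_v(\xi;s)=\sum_{c\in\Omega}\sigma_v(c)\,z_{p(v)}^{c}\,
e^{L\left(\eta^ksc-\frac12\eta^{2k}c^2+\xi c\right)}
\prod_{v':\,v\to v'}F_{v'}\bigl(c\,w_{k,k(v')};\,s\bigr),
\end{equation}
where an empty product equals $1$. Here $c$ is the value assigned to $v$, and
$\xi c$ accounts for the edge from $v$ to its parent. Expanding the recursion
and comparing with \eqref{eq:E} gives
\begin{equation}\label{eq:roots}
F(z,s)=\prod_{v\text{ a root of }\mathcal F}F_v(0;s).
\end{equation}

We claim that if the label of $v$ lies in layer $j$, then for every $\xi$
\[
\cost\bigl(F_v(\xi;\cdot)\bigr)\le C_j:=7b\,(2m^2b)^{j-1}.
\]
For $j=1$ the vertex has no children. Then \eqref{eq:rec} is a sum of $b$
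terms of the form $\alpha e^{\lambda s}$, and Lemma~\ref{lem:cost}(a),(b)
gives the bound $7b$. For $j>1$ the vertex has between $1$ and $m$ children,
all with labels in layers below $j$. By induction and
Lemma~\ref{lem:cost}(d), each product in \eqref{eq:rec} has cost at most
$2m^2C_{j-1}$. The factor in front of the product has the form
$\alpha e^{\lambda s}$ and does not increase the cost. Summing over $c$ gives
the bound $2m^2b\,C_{j-1}=C_j$. This proves the claim.

By \eqref{eq:roots} and Lemma~\ref{lem:cost}(d),
\[
\cost\bigl(F(z,\cdot)\bigr)\le2m^2C_h=7(2m^2b)^h .
\]
The sum \eqref{eq:interp} has $D^r$ terms, so
$\cost(u)\le7D^r(2m^2b)^h$. \qed

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Proposition~\ref{prop:plane} to the function $u$ of
Proposition~\ref{prop:sum}, with $J=7D^r(2r^2h^2b)^h$. The resulting field has
degree at most $4J+1\le29D^r(2r^2h^2b)^h$.
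\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Theorem~\ref{thm:general} take $r=q-1$, $h=q$ and $b=q^q$. Then $D=q^{2q}$
and
\[
b^{rh}D^{-r}=q^{q^2(q-1)-2q(q-1)}=q^{q(q-1)(q-2)} .
\]
For $q\ge4$ we have $29\cdot2^q\le q^{2q}$ and $4q\le q^2$. So the degree is
at most
\[
29\,q^{2q(q-1)}\bigl(2q^{4+q}\bigr)^q=29\cdot2^q\,q^{3q^2+2q}
\le q^{3q^2+4q}\le q^{4q^2}.
\]
This proves the first assertion.

For large $n$, let $q$ be the largest integer with $q^{4q^2}\le n$. As
$n\to\infty$ we have $\log n\sim4q^2\log q$ and $\log\log n\sim2\log q$. Hence
$2q^2\sim\log n/\log\log n$, and
\[
\log H(n)\ge(1-o(1))\,q^3\log q=(1-o(1))\,\frac q4\,\log n
=\Bigl(\frac1{4\sqrt2}-o(1)\Bigr)\frac{(\log n)^{3/2}}{(\log\log n)^{1/2}} .
\]
Since $4\sqrt2<6$, the theorem follows.
\end{proof}

We end with a consequence for the Bendixson--Dulac method. In \cite{GG}, the
limit cycles of a field $X$ are bounded by finding a polynomial $f$ and a
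number $k>0$ such that
\[
M=\langle\nabla f,X\rangle-kf\divv X
\]
does not vanish away from the origin.

\begin{corollary}\label{cor:dulac}
If $X$ has a nest of size $Z$, then every such polynomial $f$ has degree at
least $Z-1$. Hence, for the fields of Theorem~\ref{thm:main}, no such $f$ can
be found with degree bounded by a fixed polynomial in $\deg X$.
\end{corollary}

\begin{proof}
The function $M$ has constant sign on $\R^2\setminus\{0\}$. Along a limit
cycle, $df/dt=M$ at every zero of $f$. A periodic function cannot have zeros
and cross all of them strictly in the same direction, so $f$ does not vanish
on the cycle. Dividing $M$ by $f$ and integrating over a period gives
\[
k\oint\divv X\,dt=-\oint\frac Mf\,dt .
\]
The left side alternates in sign along the nest, and hence so does $f$.
Therefore $f(x,0)$ changes sign at least $Z-1$ times on $x>0$.
\end{proof}

\end{document}
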